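\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,enumerate}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cQ{\mathcal{Q}}
\def\cC{\mathcal{C}}
\def\vem{\vspace{1em}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Contact sets of sub-cubic solutions]{Contact sets of sub-cubic solutions to the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the global solutions to the thin obstacle problem that grow more slowly than $|X|^3$, in all dimensions and with no assumption on the contact set. Apart from polynomials of degree at most two, they are given by one explicit formula. Their contact sets are ellipsoids, paraboloids, cylinders over these, half-spaces, or the whole thin space.

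The same holds for the fractional obstacle problem of order $s\in(0,1)$, with $2+2s$ in place of $3$. This exponent is optimal: at the critical rate of growth, the free boundary need not lie in a quadric.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge1$, $s\in(0,1)$ and $a:=1-2s$. For $X=(x,y)\in\R^d\times\R$, set $Lu:=\operatorname{div}(|y|^a\nabla u)$. The subject of this paper is the class of \textit{global solutions} to
\begin{equation}\label{TOP}
\begin{cases}
Lu\le0&\text{ in $\R^{d+1}$,}\\
u\ge0&\text{ on $\{y=0\}$,}\\
Lu=0&\text{ in $\{y\ne0\}\cup\{u>0\}$,}\\
u(\cdot,y)=u(\cdot,-y)&\text{ for all $y\in\R$.}
\end{cases}
\end{equation}
When $s=\frac12$, the operator $L$ is the Laplacian and \eqref{TOP} is the \textit{thin obstacle problem}. For general $s$, it is the local form of the obstacle problem for $(-\Delta)^s$, see \cite{CS,CSS}. The \textit{contact set} and the \textit{flux} of a solution are
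$$
\Lambda(u):=\{x\in\R^d:u(x,0)=0\},\qquad \mu_u(x):=-\lim_{y\to0^+}y^a\partial_yu(x,y),
$$
and the \textit{free boundary} is the boundary of $\Lambda(u)$ in $\R^d$. The local theory is well developed \cite{ACS,CSS,FoS}. Our question is a global one: which sets occur as $\Lambda(u)$?

\vem

For the classical obstacle problem the answer is known. Compact contact sets with interior are ellipsoids, by the works of Dive \cite{Di}, DiBenedetto-Friedman \cite{DF} and Friedman-Sakai \cite{FSa}. Unbounded contact sets proved much harder. They were classified by Sakai \cite{Sa} in the plane, by Eberle-Shahgholian-Weiss \cite{ESW} in dimensions six and higher, and by Eberle-Figalli-Weiss \cite{EFW} in all dimensions. The new shapes are half-spaces, paraboloids and cylinders.

Solutions to \eqref{TOP} can grow at many different rates, and the picture is less complete. Eberle, Ros-Oton and Weiss \cite{ERW} parametrized the solutions with compact contact sets and polynomial growth by their expansions at infinity. For $s=\frac12$, Eberle-Yu \cite{EY} proved that a compact contact set with interior is an ellipsoid if the growth is at most quadratic, and that each ellipsoid belongs to exactly one ray of such solutions. They left the non-compact case open. Fern\'andez-Real and Yu \cite{FRY} showed that faster growth allows compact contact sets close to any compact set. They also studied solutions with bounded \textit{positivity} sets, and Kitano \cite{Ki} proved that these sets are ellipsoids when the growth is cubic. In all of these classifications, either the contact set or its complement is bounded.

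\vem

We make no assumption on the contact set, and require only that
\begin{equation}\label{Sub}
\liminf_{R\to\infty}R^{-2-2s}\sup_{B_R}|u|=0.
\end{equation}
For $s=\frac12$, this covers every solution with $u=o(|X|^3)$. The solutions turn out to be parametrized by
$$
\cQ:=\{f:\ f\text{ is a convex polynomial on $\R^d$, }\deg f\le2,\ \inf f<0\}.
$$
The sets $\{f\le0\}$ with $f\in\cQ$ are the solid ellipsoids, the solid elliptic paraboloids, the cylinders over these (slabs and half-spaces included), and $\R^d$.

Our first result says that each of these sets is a contact set:
\begin{thm}\label{Thm1}
Let $d\ge1$ and $s\in(0,1)$. For each $f\in\cQ$, formula \eqref{Formula} below defines a global solution $u_f$ to \eqref{TOP} with at most quadratic growth, and
$$
\Lambda(u_f)=\{f\le0\},\qquad\mu_{u_f}=\max\{-f,0\}^{1-s}.
$$
Every non-zero global solution that satisfies \eqref{Sub} and has this contact set is a positive multiple of $u_f$.
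\end{thm}

The main result is that there are no other solutions:
\begin{thm}\label{Thm2}
Let $d\ge1$ and $s\in(0,1)$, and let $u$ be a global solution to \eqref{TOP} satisfying \eqref{Sub}. Then either $u$ is a polynomial of degree at most two, or $u=u_f$ for a unique $f\in\cQ$.

In particular, $\Lambda(u)$ is the empty set, an affine subspace, a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\end{thm}

Finally, the rigidity is lost exactly when \eqref{Sub} fails:
\begin{thm}\label{Thm3}
Let $d\ge2$ and $s\in(0,1)$. There is a global solution to \eqref{TOP} with $|u(X)|\le C(1+|X|)^{2+2s}$ whose free boundary is not contained in the zero set of any non-zero polynomial of degree at most two.
\end{thm}

\begin{rem}
The main new case of Theorem \ref{Thm2} is that of unbounded contact sets, already for $s=\frac12$ and quadratic growth. For $s=\frac12$, the compact case is the theorem of \cite{EY}. For other $s$, the compact case is closely related to known results on fractional Laplacians and Riesz energies on ellipsoids \cite{AJS,FMM}. We include a short proof of it.
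\end{rem}

\begin{rem}
Theorem \ref{Thm3} shows that the quadrics found in \cite{Ki} at cubic growth do not persist without the boundedness assumption. Our example has frequency $2$ at the origin and $2+2s$ at infinity. It should be distinguished from the recent construction of a free boundary point of frequency $3$ in \cite{FR}.
\end{rem}

As in \cite{ESW,EFW}, we treat an unbounded contact set by comparing $u$ with a paraboloid solution. In those works the paraboloid is selected through an expansion of a potential at infinity, which is delicate in low dimensions. Here we match only the values and the tangential gradients of the two solutions at one distant point. Seen from that distance, both contact sets are close to a half-line. A Liouville theorem in the complement of the half-line then forces the two solutions to agree. One argument covers all $d$ and $s$, including those for which the half-line has positive capacity.

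\vem

Sections \ref{SecNot} and \ref{SecPre} contain notation and preliminaries. The solutions $u_f$ are constructed in Section \ref{SecModel}, and compact contact sets are treated in Section \ref{SecCpt}. Section \ref{SecUniq} establishes the uniqueness principle just described. We use it in Section \ref{SecUnb} to prove Theorems \ref{Thm1} and \ref{Thm2}. Theorem \ref{Thm3} is proved in Section \ref{SecCrit}. The appendix reduces \eqref{Sub} to quadratic growth.

\section{Notation}\label{SecNot}
We identify $\R^d$ with the thin space $\{y=0\}$, and write $x=(x',x_d)$ with $x'\in\R^{d-1}$. The ball in $\R^{d+1}$ with center $0$ and radius $R$ is $B_R$. We put $v_\pm:=\max\{\pm v,0\}$ and
$$
\ell:=\{te_d:t\ge0\}\subset\R^d.
$$
For $\alpha=(\alpha_1,\dots,\alpha_k)$ with $0\le k\le d$, let
$$
p_\alpha(X):=\sum_{1\le j\le k}\alpha_j\Big(x_j^2-\frac{y^2}{1+a}\Big),
$$
so that $Lp_\alpha=0$.

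All functions on $\R^{d+1}$ are even in $y$. The Sobolev space $H^1$ and the averages $\fint$ refer to the measure $|y|^adX$. A continuous function $v\in H^1_{loc}$ is \textit{$L$-harmonic}, a \textit{subsolution} or a \textit{supersolution} if, respectively, $Lv=0$, $Lv\ge0$ or $Lv\le0$ weakly. The word \textit{solution} is reserved for \eqref{TOP}. \textit{At most quadratic growth} means $|u|\le C(1+|X|^2)$. The notation $O(|X|^\kappa)$ refers to $|X|\to\infty$.

\section{Preliminaries}\label{SecPre}
\subsection{The linear equation}
We use the following standard facts, see \cite{FKS,HKM} and \cite[Section 2]{CSS}.
\begin{enumerate}[(L1)]
\item The maximum principle and the inequalities of Caccioppoli and Harnack hold. If $v\ge0$ is a subsolution and $w\ge0$ is a supersolution in $\R^{d+1}$, then for every $q>0$ and some $q_0>0$,
$$
\sup_{B_R}v\le C_q\Big(\fint_{B_{2R}}v^q\Big)^{1/q},\qquad\Big(\fint_{B_R}w^{q_0}\Big)^{1/q_0}\le C\inf_{B_R}w.
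$$
\item If $v$ is continuous and is a subsolution in $\{v>0\}$, then $v_+$ is a subsolution. Closed sets of zero capacity are removable for bounded $L$-harmonic functions.
\item If $v$ is $L$-harmonic in $B_r(X)$, then $|D_x^kv(X)|\le C_kr^{-k}\sup_{B_r(X)}|v|$. An entire $L$-harmonic function with polynomial growth is a polynomial. Such a polynomial is determined by its trace on $\R^d$ and has the same degree as its trace.
\end{enumerate}

We also need a boundary Harnack inequality. The barrier in its proof comes from \cite{ACS,CSS}, and the argument for part (2) from \cite{DS}.
\begin{lem}\label{LemBH}
Let $S\subset\R^d$ be closed. Let $g\ge0$ be continuous in $\R^{d+1}$ and $L$-harmonic outside $S$. The following hold for all $R>0$, with $C=C(d,s)$.
\begin{enumerate}[(1)]
\item If $v\ge0$ is a subsolution in $\R^{d+1}$ that vanishes on $S$, then
$$
g(0,R)\,v\le C\Big(\sup_{B_{2R}}v\Big)\,g\quad\text{ in }B_R.
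$$
\item If $g$ vanishes on $S$, then $\sup_{B_{2R}}g\le Cg(0,R)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $R=1$ and $g(0,1)=1$.

For (1), assume $\sup_{B_2}v=1$ and define $\delta>0$ by $d\delta^2/(1+a)=\frac18$. Harnack's inequality gives $C$ with $Cg\ge2$ in $B_2\cap\{|y|\ge\delta\}$. It remains to consider $X_0=(x_0,y_0)\in B_1$ with $|y_0|<\delta$. Let $Z:=\{|x-x_0|<\frac12,\ |y|<\delta\}\subset B_2$. The function
$$
Cg-v+8\Big(|x-x_0|^2-\frac{d}{1+a}y^2\Big)
$$
is a supersolution in $Z\setminus S$, and it is non-negative on $\partial Z$ and on $Z\cap S$. Hence it is non-negative at $X_0$, which gives $v(X_0)\le Cg(X_0)$.

For (2), note that $g$ is a subsolution by (L2). Harnack chains give $g\le C|y|^{-n}$ in $B_4$ for some $n=n(d,s)$. Now apply (L1) with $nq<1+a$.
\end{proof}

\subsection{Solutions to the thin obstacle problem}
The basic regularity result is the following.
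\begin{prop}[{\cite[Section 4]{CSS}}]\label{PropReg}
If $u$ is a solution in $B_1$, then $u$, $\nabla_xu$ and $y^a\partial_yu$ are H\"older continuous in $B_{1/2}\cap\{y\ge0\}$, with norms at most $C\sup_{B_1}|u|$. A locally bounded sequence of solutions has a subsequence that converges to a solution, locally uniformly and in $H^1_{loc}$, with locally uniform convergence of the fluxes.
\end{prop}
Thus $Lu=-2\mu_u\,\mathcal H^d|_{\{y=0\}}$, where $\mu_u\ge0$ vanishes outside $\Lambda(u)$. For $e\in\R^d$, the derivative $\partial_eu$ is continuous, is $L$-harmonic outside $\Lambda(u)$, and vanishes on $\Lambda(u)$. So $(\partial_eu)_\pm$ are subsolutions by (L2).

If $u_1$ and $u_2$ are solutions, then $u_1$ is $L$-harmonic in $\{u_1>u_2\}$. Therefore
\begin{equation}\label{Diff}
(u_1-u_2)_+\text{ is a subsolution, and it vanishes on }\Lambda(u_1).
\end{equation}
In particular, $|u|$ is a subsolution for every solution $u$.

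For a solution $u\not\equiv0$, define the height and Almgren's frequency by
$$
H(u;r):=r^{-d-a}\int_{\partial B_r}|y|^au^2,\qquad N(u;r):=\frac{r\int_{B_r}|y|^a|\nabla u|^2}{\int_{\partial B_r}|y|^au^2}.
$$
The identities $u\mu_u=(x\cdot\nabla_xu)\mu_u=0$ lead to the monotonicity formula:
\begin{prop}[\cite{ACS,CS,CSS}]\label{PropAlm}
The function $N(u;\cdot)$ is non-decreasing, and it is constant only if $u$ is homogeneous. Moreover, $r\frac{d}{dr}\log H(u;r)=2N(u;r)$.
\end{prop}
By (L1), we have $\sup_{B_r}|u|\le CH(u;2r)^{1/2}$. So if $u$ is global and $N(u;\cdot)\le\nu$, then $u=O(|X|^\nu)$. As $r\to0$, the rescalings $u(r\,\cdot)/H(u;r)^{1/2}$ converge along subsequences to non-zero global solutions that are homogeneous of degree $N(u;0^+)$. These are the \textit{blow-ups} of $u$. If $N(u;\infty)<\infty$, then letting $r\to\infty$ gives in the same way the \textit{blow-downs}, of degree $N(u;\infty)$.

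The next statement is proved in the appendix.
\begin{prop}\label{PropGap}
A global solution satisfying \eqref{Sub} has at most quadratic growth.
\end{prop}

Quadratic growth implies convexity in $x$. For compact contact sets this is \cite[Theorem 2]{ERW}.
\begin{prop}\label{PropConv}
Let $u$ be a global solution with at most quadratic growth. Then $u(\cdot,y)$ is convex for each $y$, and so $\Lambda(u)$ is convex. If $\Lambda(u)$ contains a half-line with direction $e$, then $\partial_eu\le0$ in $\R^{d+1}$.
\end{prop}
\begin{proof}
Fix $z\in\R^d\setminus\{0\}$, and set $v(X):=u(X+z)-u(X)$ and $g(X):=v(X)-v(X-z)$. If $g(X)<0$, then $X\notin\Lambda(u)$, so $g$ is a supersolution near $X$. Thus $g_-$ is a subsolution.

Proposition \ref{PropReg} gives $|\nabla_xu|\le C(1+|X|)$. By \eqref{Diff}, Caccioppoli's inequality applies to $v_\pm$. Hence, for large $R$,
$$
\sup_{B_R}g_-^2\le C\fint_{B_{2R}}g^2\le C|z|^2\fint_{B_{3R}}|\nabla v|^2\le\frac{C|z|^2}{R^2}\fint_{B_{4R}}v^2\le C|z|^4.
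$$
So $m:=\sup g_-$ is finite. Suppose $m>0$. The weak Harnack inequality for $m-g_-$ shows that $g(R\,\cdot)\to-m$ in measure on $B_1$ as $R\to\infty$. Along a subsequence, $R^{-2}u(R\,\cdot)$ converges to a global solution $u_\infty$, smoothly in $\{y\ne0\}$. There we have $g(R\,\cdot)\to z\cdot D_x^2u_\infty z$. By analyticity, $z\cdot D_x^2u_\infty z=-m$ in $\{y\ne0\}$. By continuity, $t\mapsto u_\infty(tz,0)$ is a strictly concave parabola. This contradicts $u_\infty(\cdot,0)\ge0$, and convexity follows.

For $y>0$ we now have $\partial_y(y^a\partial_yu)=-y^a\Delta_xu\le0$. Since $\mu_u\ge0$, this gives $u(x,y)\le u(x,0)$. If $\Lambda(u)$ contains a half-line with direction $e$, then each convex function $u(\cdot,y)$ is bounded above on that half-line. Hence it is non-increasing in the direction $e$ on all of $\R^d$.
\end{proof}

\section{Solutions with prescribed contact sets}\label{SecModel}
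Our formula is a version of the classical expression for the potential of an ellipsoid in confocal coordinates \cite{Ke}. It is arranged so that no integral extends to infinity. This lets it cover all $f\in\cQ$ at once.

Let $f(x)=x\cdot Mx+2b\cdot x+c$ belong to $\cQ$, so that $M\ge0$. For $t>0$, define
$$
f_t(x):=\min_{z\in\R^d}\Big\{f(z)+\frac{|x-z|^2}{t}\Big\}=f(x)-t(Mx+b)\cdot(I+tM)^{-1}(Mx+b),
$$
and $F(X,t):=f_t(x)+y^2/t$. We also set
\begin{gather*}
\sigma(t):=\tr\big(M(I+tM)^{-1}\big),\qquad\omega(t):=t^{s-1}\det(I+tM)^{-1/2},\\
\Theta(t):=\omega(t)+\frac12\int_0^t\sigma\omega.
\end{gather*}
Direct differentiation gives
\begin{equation}\label{Ident}
\partial_tF=-\tfrac14|\nabla_XF|^2,\qquad\Delta f_t=2\sigma(t),\qquad\Theta'(t)=-(1-s)\frac{\omega(t)}{t}.
\end{equation}

Let $K:=\{f\le0\}\subset\R^d$. For $X\in\R^{d+1}\setminus K$, we have $\partial_tF(X,\cdot)<0$, $F(X,0^+)>0$ and $F(X,\infty)=\inf f<0$. So $F(X,\cdot)$ has a unique zero $\tau=\tau(X)>0$, which is smooth in $X$. For $X\in K$, we have $F(X,t)<0$ for all $t>0$. Hence $\tau$ extends continuously by $0$ on $K$. We define $u_f:=0$ on $K$, and
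\begin{equation}\label{Formula}
u_f(X):=\frac{1-s}{2}\int_0^{\tau(X)}f_t(x)\,\omega(t)\,dt-\frac{y^2}{2}\,\Theta(\tau(X))\quad\text{ for }X\notin K.
\end{equation}
This construction commutes with rigid motions of $\R^d$ and with the addition of variables on which $f$ does not depend. For $\lambda>0$, it also satisfies
\begin{equation}\label{Scale}
\lambda^2u_f(X/\lambda)=u_{\lambda^2f(\cdot/\lambda)}(X).
\end{equation}

\begin{lem}\label{LemModel}
The function $u_f$ is a global solution, with $\Lambda(u_f)=K$ and $\mu_{u_f}=(f_-)^{1-s}$.
\end{lem}
\begin{proof}
By \eqref{Ident}, the derivative of the right-hand side of \eqref{Formula} with respect to $\tau$ is $\frac{1-s}2\omega(\tau)F(X,\tau)=0$. Thus, outside $K$,
$$
\nabla_xu_f=\frac{1-s}2\int_0^\tau\nabla f_t\,\omega\,dt,\qquad\partial_yu_f=-y\,\Theta(\tau).
$$
Since $\nabla\tau=-\nabla_XF/\partial_tF$, we have $\nabla_XF\cdot\nabla\tau=4$. With $1+a=2(1-s)$, this gives
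$$
|y|^{-a}Lu_f=(1-s)\Big[\int_0^\tau\sigma\omega-2\Theta(\tau)+\frac12\omega(\tau)\,\nabla_XF\cdot\nabla\tau\Big]=0.
$$
As $u_f$ is smooth outside $K$ and even in $y$, it is $L$-harmonic outside $K$.

From $y^2/\tau=-f_\tau(x)$ we get
$$
|y|^{2-2s}\Theta(\tau)=\frac{(-f_\tau(x))^{1-s}}{\det(I+\tau M)^{1/2}}+\frac{|y|^{2-2s}}2\int_0^\tau\sigma\omega.
$$
The right-hand side extends continuously to $\R^{d+1}$, with trace $(f_-)^{1-s}$ on $\R^d$. It follows that $u_f$ is continuous, that it lies in $H^1_{loc}$, and that its flux is $(f_-)^{1-s}\ge0$. Finally, if $x\in\R^d\setminus K$, then $f_t(x)>0$ for $t<\tau$, and so $u_f(x,0)>0$.
\end{proof}

After a rigid motion, each $f\in\cQ$ takes one of the forms
\begin{equation}\label{Normal}
f=\sum_{1\le j\le k}m_jx_j^2-c\quad(k\le d),\qquad f=\sum_{1\le j\le k}m_jx_j^2-2\beta x_d\quad(k<d),
\end{equation}
with $k\ge0$ and $m_j,c,\beta>0$. The behavior of $u_f$ at infinity can be prescribed:
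\begin{lem}\label{LemBlow}
For $f$ as in \eqref{Normal}, the solution $u_f$ has at most quadratic growth. As $R\to\infty$, we have $R^{-2}u_f(RX)\to p_\alpha(X)$ for $y\ne0$, where
$$
\alpha_j=\frac{1-s}2\int_0^\infty\frac{m_j}{1+tm_j}\,\omega(t)\,dt\qquad(1\le j\le k).
$$
The map $(m_j)\mapsto(\alpha_j)$ does not depend on $c$ or $\beta$, and it sends $(0,\infty)^k$ onto $(0,\infty)^k$.
\end{lem}
\begin{proof}
We have $f_t=\sum_j\frac{m_jx_j^2}{1+tm_j}-g_t$, where $g_t=c$ or $g_t=2\beta x_d+\beta^2t$. The equation for $\tau$ implies
$$
y^2/\tau\le g_\tau\le|X|^2/\tau.
$$
So $\tau\le C|X|^2$ in the first case and $\tau\le C|X|$ in the second. In both cases, $\int_0^\tau|g_t|\omega\,dt$ and $y^2\omega(\tau)\le|y|^{2s}g_\tau^{1-s}$ are $O(|X|^{1+s})$. Therefore
$$
u_f=\frac{1-s}2\sum_{1\le j\le k}\Big(x_j^2-\frac{y^2}{1+a}\Big)\int_0^\tau\frac{m_j\,\omega}{1+tm_j}\,dt+O(|X|^{1+s}).
$$
The integrals converge at infinity, since $\omega\le t^{s-1}$. The inequality $y^2\le\tau g_\tau$ shows that $\tau(RX)\to\infty$ when $y\ne0$. This proves the first two claims.

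For the last one, let $k\ge1$ and consider
$$
J(m):=\int_0^\infty t^{s-2}\Big(1-\prod_{1\le j\le k}(1+tm_j)^{-1/2}\Big)dt\ \ge\ c_s\max_jm_j^{1-s},
$$
where $c_s>0$. Given $\alpha\in(0,\infty)^k$, the function $\sum_j\alpha_j\log m_j-(1-s)J(m)$ tends to $-\infty$ as $m$ leaves every compact subset of $(0,\infty)^k$. At a maximum point we have $\alpha_j=(1-s)m_j\partial_jJ(m)$, which is the required identity.
\end{proof}

\section{Solutions with compact contact sets}\label{SecCpt}
We expand the solution at infinity as in \cite{ERW,EY}. We then match the total flux rather than the constant term, so that the argument also works when the fundamental solution does not decay.
\begin{prop}\label{PropCpt}
Let $u$ be a global solution with at most quadratic growth, and let $\Lambda(u)$ be compact. Then $u$ is a polynomial of degree at most two, or $u=u_f$ for some $f\in\cQ$.
\end{prop}
\begin{proof}
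By (L3), we may assume $\mu_u\not\equiv0$. Let $\Gamma$ be the fundamental solution with $L\Gamma=-\delta_0$. It is a multiple of $|X|^{2s-d}$, or of $\log|X|$ if $d=2s$ (see \cite{CS}). Let $V(X):=2\int_{\R^d}\Gamma(X-z)\mu_u(z)\,dz$. As $|X|\to\infty$, we have
$$
V=2\Gamma\int\mu_u+o(1),\qquad\nabla_xV=o(1).
$$
By (L3), $u=p+b\cdot x+c_0+V$, where $p$ is a $2$-homogeneous $L$-harmonic polynomial. Clearly $p(\cdot,0)\ge0$.

Suppose that $p(e,0)=0$ for some $e\ne0$, and choose the sign of $e$ so that $b\cdot e\le0$. Then $\partial_ep=0$, and the subsolution $(\partial_eu)_+$ tends to $0$ at infinity. Hence $\partial_eu\le0$. The non-empty set $\Lambda(u)$ then contains a half-line, a contradiction. Thus $p(\cdot,0)$ is positive definite. After a rigid motion, $b=0$ and $p=p_\alpha$ with $\alpha\in(0,\infty)^d$.

Take $f=\sum_{j\le d}m_jx_j^2-c$, with $(m_j)$ corresponding to $\alpha$ in Lemma \ref{LemBlow}, and with $c>0$ chosen so that $\int(f_-)^{1-s}=\int\mu_u$. The solution $u_f$ has an expansion of the same kind. Its quadratic part is $p_\alpha$, and its linear part vanishes by symmetry. So $w:=u-u_f$ has a finite limit at infinity.

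Suppose that this limit is non-negative, the other case being symmetric. Then $w\ge0$ by \eqref{Diff} and the maximum principle. On $\Lambda(u)$ both solutions vanish, so $\mu_u\le\mu_{u_f}$ there. Elsewhere $\mu_u=0$. Since the two fluxes have the same integral, they coincide. Hence $w$ is bounded and $L$-harmonic, and therefore constant. It vanishes where $\mu_u>0$, so $u=u_f$.
\end{proof}

\section{Uniqueness for contact sets close to a half-line}\label{SecUniq}
Define
$$
\gamma:=\max\Big\{0,\,s-\frac{d-1}2\Big\},\qquad\psi_0:=(|X|-x_d)^\gamma,\qquad\psi_1:=(x_d+\gamma|X|)\,\psi_0,
$$
with $\psi_0\equiv1$ when $\gamma=0$. Note that $\gamma\le s$, and that $\gamma>0$ only when $d=1$, or when $d=2$ and $s>\frac12$. A direct computation shows that $\psi_0$ and $\psi_1$ are $L$-harmonic outside $\ell$. They are homogeneous of degrees $\gamma$ and $1+\gamma$.

We begin with a Liouville theorem. The eigenfunctions in its proof also appear in \cite{RS}.
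\begin{lem}\label{LemLiou}
Let $W$ be $L$-harmonic in $\R^{d+1}\setminus\ell$, with $|W|\le C_R\psi_0$ in $B_R\setminus\ell$ for every $R$. Suppose that $W=O(|X|^\kappa)$ for some $\kappa<2$. Then
\begin{equation}\label{Span}
W=c_0\psi_0+c_1\psi_1+b\cdot x'\quad\text{ for some }c_0,c_1\in\R,\ b\in\R^{d-1}.
\end{equation}
If $\kappa<1$, then $c_1=0$ and $b=0$.
\end{lem}
\begin{proof}
The last claim follows from \eqref{Span} by homogeneity. Let $\rho:=|(x',y)|$. On functions of $(x_d,\rho)$, the measure $|y|^adX$ reduces to a multiple of $\rho^{d-2s}d\rho\,dx_d$.

If $\gamma=0$, then $d-2s\ge1$, and logarithmic cut-offs in $\rho$ show that $\ell$ has zero capacity. By (L2) and (L3), $W$ is an affine function of $x$, which is \eqref{Span}.

Now let $\gamma>0$, so that $d-2s=1-2\gamma$. The function $W$ extends continuously by $0$ on $\ell$. By (L2), $W\in H^1_{loc}(\R^{d+1})$. The weak equation for $W$ holds for all compactly supported continuous test functions in $H^1$ that vanish on $\ell$.

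\medskip
\noindent\textit{Step 1: Reduction to functions of $(x_d,\rho)$.}

For $d=1$ there is nothing to do. For $d=2$, write $(x_1,y)=\rho(\cos\theta,\sin\theta)$, and let a bar denote the average in $\theta$ with respect to $|\sin\theta|^ad\theta$. For a compactly supported Lipschitz function $\varphi$, we have
$$
\int|y|^a\nabla\overline W\cdot\nabla\varphi=\int|y|^a\nabla W\cdot\nabla\overline\varphi.
$$
Since $\varphi-\overline\varphi$ vanishes on the $x_2$-axis, it follows that $W-\overline W$ is $L$-harmonic in $\R^3$. By (L3) it is an affine function of $x$. It vanishes on the axis, so it is a multiple of $x_1$. The function $\overline W$ satisfies the hypotheses of the lemma, and we may assume $W=\overline W$.

\medskip
\noindent\textit{Step 2: Separation of variables.}

Write $(x_d,\rho)=r(\cos\vartheta,\sin\vartheta)$, and set $m(\vartheta):=\sin^{1-2\gamma}\vartheta$. Let $P_k$ be the Jacobi polynomials with parameters $(\gamma,-\gamma)$. In particular, $P_0=1$ and $P_1(\zeta)=\zeta+\gamma$. The functions $\phi_k(\vartheta):=(1-\cos\vartheta)^\gamma P_k(\cos\vartheta)$ form a complete orthogonal system in $L^2((0,\pi),m\,d\vartheta)$, and
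$$
-(m\phi_k')'=(k+\gamma)(k+1-\gamma)\,m\phi_k.
$$
Moreover, $\phi_k(0)=0$, and $m\phi_k'$ is bounded and tends to $0$ at $\vartheta=\pi$.

Test the equation for $W$ with $\eta(r)\phi_k(\vartheta)$, where $\eta\in C_c^\infty(0,\infty)$, and integrate by parts in $\vartheta$. There are no boundary terms, since $W=0$ at $\vartheta=0$. We find that $w_k(r):=\int_0^\pi W\phi_km\,d\vartheta$ solves
$$
r^2w_k''+(2-2\gamma)rw_k'=(k+\gamma)(k+1-\gamma)w_k.
$$
So $w_k$ is a combination of $r^{k+\gamma}$ and $r^{\gamma-k-1}$. The second is excluded because $W$ is bounded near $0$. The first is excluded for $k\ge2$ by the growth of $W$. The terms $k=0$ and $k=1$ give $\psi_0$ and $\psi_1$.
\end{proof}

The lemma will be applied to limits of functions in the following class.
\begin{defi}\label{DefAdm}
For $\eps>0$, let $T_\eps:=\{x\in\R^d:\dist(x,\ell)\le\eps(1+|x|)\}$. A continuous function $w$ on $\R^{d+1}$ is \textit{$\eps$-admissible} if
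\begin{enumerate}[(i)]
\item $w$ is $L$-harmonic outside $T_\eps$;
\item $w_+$ and $w_-$ are subsolutions in $\R^{d+1}$;
\item there are $\xi^\pm\in\R^d$ with $|\xi^\pm|\le\eps$ such that $w_\pm=0$ on $\xi^\pm+\ell$.
\end{enumerate}
\end{defi}
The two half-lines in (iii) need not be the same. If $w$ is $\eps$-admissible, then so is $w(R\,\cdot)$ for $R\ge1$.

\begin{lem}\label{LemComp}
Let $w_n$ be $\eps_n$-admissible, with $\eps_n\to0$. Suppose that $\sup_{B_R}|w_n|\le CR^\kappa$ for all $n$ and all $R\ge1$, where $\kappa<2$. Then, along a subsequence, $w_n\to W$ and $\nabla_xw_n\to\nabla_xW$ locally uniformly outside $\ell$, where $W$ is as in Lemma \ref{LemLiou}. If $\sup_{B_1}|w_n|=1$ for all $n$, then $W\not\equiv0$.
\end{lem}
\begin{proof}
A compact set that misses $\ell$ also misses $T_{\eps_n}$ for large $n$. So the convergence follows from interior estimates, and $W$ is $L$-harmonic outside $\ell$. Lemma \ref{LemBH}(1), with $S=\xi_n^\pm+\ell$ and $g=\psi_0(\cdot-\xi_n^\pm)$, gives $(w_n)_\pm\le C_R\psi_0(\cdot-\xi^\pm_n)$ in $B_R$. Hence $|W|\le C_R\psi_0$ in $B_R\setminus\ell$. Finally, (L1) and dominated convergence give
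$$
\limsup_{n\to\infty}\,\sup_{B_1}w_n^2\le C\lim_{n\to\infty}\fint_{B_2}w_n^2=C\fint_{B_2}W^2.\qedhere
$$
\end{proof}

We can now state the uniqueness principle. Its proof is a scaling argument in the manner of Simon \cite{Si}.
\begin{prop}\label{PropUniq}
There is $\eps_0=\eps_0(d,s)>0$ such that an $\eps_0$-admissible function $w$ vanishes identically in each of the following cases:
\begin{enumerate}[(1)]
\item $w=O(|X|^s)$ and $w(-e_d)=0$;
\item $w=O(|X|^{1+s})$, $w(-e_d)=0$ and $\nabla_xw(-e_d)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $\kappa\in(s,1)$ in case (1), and $\kappa\in(1+s,2)$ in case (2). Suppose that there are $\eps_n$-admissible counterexamples $w_n\not\equiv0$ with $\eps_n\to0$. The function $R\mapsto R^{-\kappa}\sup_{B_R}|w_n|$ tends to $0$ at infinity, so it attains its maximum over $[1,\infty)$ at some $R_n$. The functions
$$
W_n:=\frac{w_n(R_n\,\cdot)}{\sup_{B_{R_n}}|w_n|}
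$$
are $\eps_n$-admissible. They satisfy $\sup_{B_1}|W_n|=1$, and $\sup_{B_R}|W_n|\le R^\kappa$ for $R\ge1/R_n$. Lemma \ref{LemComp} gives a limit $W\not\equiv0$ of the form \eqref{Span}, with $W=c_0\psi_0$ in case (1). In both cases, $W$ is a sum of homogeneous functions of degrees less than $\kappa$.

If $R_n\to\infty$ along a subsequence, then $|W|\le|X|^\kappa$ also near the origin. This is impossible.

Otherwise, we may assume $1/R_n\to t_0>0$. Then $W(-t_0e_d)=0$, which is a contradiction in case (1). In case (2) we also have $\nabla_xW(-t_0e_d)=0$. Since $\psi_0$ and $\psi_1$ are even in $x'$, this gives $b=0$. Moreover, the function
$$
t\mapsto W(-te_d)=2^\gamma t^\gamma\big(c_0-(1-\gamma)c_1t\big)
$$
has a double zero at $t_0$. So $c_0=c_1=0$, again a contradiction.
\end{proof}

\section{Solutions with unbounded contact sets}\label{SecUnb}
In Lemmas \ref{LemCone}--\ref{LemValley} and Proposition \ref{PropUnb}, $u$ is a global solution with at most quadratic growth such that
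\begin{equation}\label{Stand}
K:=\Lambda(u)\text{ is unbounded, and }\partial_eu\not\equiv0\text{ for every }e\in\R^d\setminus\{0\}.
\end{equation}

The first step is to see that $K$ looks like a half-line from far away. The boundary Harnack inequality is used here as in \cite{CRS}.
\begin{lem}\label{LemCone}
After a rigid motion of $\R^d$, we have
\begin{equation}\label{Position}
\ell\subset K\subset\{x_d\ge0\},\quad\text{and for each $\eps>0$, }\ K/R\subset T_\eps\text{ for all large $R$.}
\end{equation}
The function $h:=-\partial_{x_d}u$ is then positive outside $K$.
\end{lem}
\begin{proof}
The set $K$ is closed, convex and unbounded. So its recession cone $\cC:=\{e:K+e\subset K\}$ is not $\{0\}$.

Let $\mathcal M$ be the class of continuous functions $g\ge0$, $g\not\equiv0$, that vanish on $K$ and are $L$-harmonic outside $K$. They are positive outside $K$ by Harnack's inequality. If $g_1,g_2\in\mathcal M$, Lemma \ref{LemBH} shows that $g_1/g_1(0,R)$ and $g_2/g_2(0,R)$ are comparable in $B_R$, uniformly in $R$. Therefore $\inf g_1/g_2>0$, the infimum being taken outside $K$. If $c$ is this infimum, then $g_1-cg_2$ cannot belong to $\mathcal M$, and so it vanishes. Thus all elements of $\mathcal M$ are proportional.

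By Proposition \ref{PropConv} and \eqref{Stand}, we have $-\partial_eu\in\mathcal M$ for every $e\in\cC\setminus\{0\}$. Using \eqref{Stand} again, we conclude that $\cC$ is a half-line. After a rotation, $\cC=\ell$ and $h\in\mathcal M$.

The sets $K\cap\{x_d\le t\}$ contain no half-line, so they are compact. Hence $x_d$ attains its minimum on $K$, and we move a minimum point to the origin. Finally, $x/|x|\to e_d$ as $|x|\to\infty$ in $K$, because every limit point lies in $\cC$. This gives the last part of \eqref{Position}.
\end{proof}

From now on we assume \eqref{Position}.
\begin{lem}\label{Lemh}
We have $h=O(|X|^s)$. As $R\to\infty$,
$$
\frac{h(R\,\cdot)}{h(-Re_d)}\to2^{-\gamma}\psi_0\quad\text{ locally uniformly outside }\ell.
$$
\end{lem}
\begin{proof}
The function $U:=(|(x_d,y)|-x_d)^s$ is $\psi_0$ for $d=1$. It vanishes on $S:=\{x_d\ge0,\ y=0\}\supset K$ and is $L$-harmonic outside $S$. Lemma \ref{LemBH}(1) gives $h(0,R)\,U\le CR^sh$ in $B_R$. We evaluate this at $-re_d$ and use Lemma \ref{LemBH}(2), with $K$ in place of $S$, to get
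$$
\sup_{B_R}h\le C(R/r)^s\,h(-re_d)\quad\text{ for }0<r\le R.
$$
This proves the first claim. By \eqref{Position}, it also shows that Lemma \ref{LemComp} applies, with $\kappa=s$, to $h(R_n\,\cdot)/h(-R_ne_d)$ for any $R_n\to\infty$. Each limit is a multiple of $\psi_0$ and equals $1$ at $-e_d$.
\end{proof}

This bound on a single derivative determines the quadratic part of $u$:
\begin{lem}\label{LemExp}
After a rotation in $x'$, there is $\alpha\in(0,\infty)^{d-1}$ such that
$$
u=p_\alpha+O(|X|^{1+s}).
$$
\end{lem}
\begin{proof}
\textit{Step 1: The expansion.}

Let $\Sigma:=\{X:x_d\le-1,\ x_d\le-|X|/2\}$. This set is convex, and $\Sigma-te_d\subset\Sigma$ for $t\ge0$. For $X\in\Sigma$, the ball $B_{|X|/2}(X)$ misses $K$. So (L3) and Lemma \ref{Lemh} give
$$
|D_x^2u|\le C,\qquad|\nabla_xh|\le C|X|^{s-1},\qquad|D_x^2h|\le C|X|^{s-2}\quad\text{ in }\Sigma.
$$
For any $X$, the point $X-te_d$ lies in $\Sigma$ once $t\ge1+2|X|$. Since $\frac{d}{dt}D_x^2u(X-te_d)=D_x^2h(X-te_d)$, the limit
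$$
A(X):=\lim_{t\to\infty}D_x^2u(X-te_d)
$$
exists locally uniformly in $\R^{d+1}$, and $|D_x^2u-A|\le C|X|^{s-1}$ in $\Sigma$. The entries of $A$ are bounded entire $L$-harmonic functions, so $A$ is constant. We have $A\ge0$ by convexity, and $Ae_d=0$ by the bound on $\nabla_xh$. After a rotation in $x'$, we get $A=D_x^2p_\alpha$ with $\alpha\in[0,\infty)^{d-1}$.

Let $v:=u-p_\alpha$, so that $|D_x^2v|\le C|X|^{s-1}$ in $\Sigma$. Taylor's formula on segments issuing from $-e_d$ gives $|v|\le C|X|^{1+s}$ in $\Sigma\cap\{y=0\}$. For $(x,y)\in\Sigma$ with $y>0$, the equation gives
$$
y^a\partial_yv(x,y)=-\int_0^yt^a\Delta_xv(x,t)\,dt.
$$
Hence $|v(x,y)-v(x,0)|\le Cy^2|X|^{s-1}$, and $|v|\le C|X|^{1+s}$ in all of $\Sigma$. Finally, $\partial_{x_d}v=-h=O(|X|^s)$. Integrating from $X-(1+2|X|)e_d$ to $X$ extends the bound to all large $X$.

\medskip
\noindent\textit{Step 2: The coefficients are positive.}

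Suppose that $\alpha_j=0$ for some $j<d$. Then $|u(X\pm Re_j)-u(X)|\le CR^{1+s}$ for $X\in B_R$ and $R\ge1$. By convexity, $\partial_{x_j}u=O(|X|^s)$. Fix $R$ with $K/R\subset T_{\eps_0}$. Choose $c\in\R$ so that $w:=\partial_{x_j}u+ch$ vanishes at $-Re_d$. The function $w(R\,\cdot)$ is $\eps_0$-admissible, so $w\equiv0$ by Proposition \ref{PropUniq}(1). This contradicts \eqref{Stand}.
\end{proof}

Next we choose the point at which $u$ will be matched with a paraboloid solution. By Lemma \ref{LemExp}, for each $R\ge0$ the function $u$ attains its minimum over $\{x_d=-R,\ y=0\}$. Let $X_R$ be a minimum point. Then
\begin{equation}\label{Grad}
\nabla_xu(X_R)=-h(X_R)\,e_d.
\end{equation}
\begin{lem}\label{LemValley}
As $R\to\infty$, we have
$$
X_R=-Re_d+o(R),\qquad\frac{u(X_R)}{R\,h(X_R)}\to\frac1{1+\gamma},\qquad\frac{h(X_R)^2}{u(X_R)}\to0.
$$
\end{lem}
\begin{proof}
Write $X_R=(x_R',-R,0)$. Lemma \ref{LemExp} and $u(X_R)\le u(-Re_d)$ give $|x_R'|^2\le C(R+|x'_R|)^{1+s}$ for large $R$. So $x_R'=o(R)$.

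By \eqref{Grad} and convexity, $u(X_t)\ge u(X_R)+h(X_R)(t-R)$ for all $t,R\ge0$. Thus $R\mapsto u(X_R)$ is convex, and $h(X_R)$ is a subgradient of it. In particular, $h(X_R)$ is non-decreasing in $R$. Since $u(X_0)=0$, we obtain
$$
\frac{u(X_R)}{R\,h(X_R)}=\int_0^1\frac{h(X_{tR})}{h(X_R)}\,dt.
$$
The integrand lies in $[0,1]$. By Lemma \ref{Lemh} and the first claim, it tends to $t^\gamma$ for each $t\in(0,1]$. This gives the second claim. The third follows, because $h(X_R)=O(R^s)$.
\end{proof}

\begin{prop}\label{PropUnb}
Under \eqref{Stand}, we have $u=u_f$ for some $f\in\cQ$.
\end{prop}
\begin{proof}
\textit{Step 1: A paraboloid solution with the same quadratic part.}

Let $\alpha$ be given by Lemma \ref{LemExp}. By Lemma \ref{LemBlow}, there is $f^*=\sum_{j<d}m_jx_j^2-2x_d$ such that $u^*:=u_{f^*}$ satisfies $R^{-2}u^*(R\,\cdot)\to p_\alpha$. The contact set $K^*=\{f^*\le0\}$ contains no line, and $u^*$ satisfies \eqref{Stand} and \eqref{Position}. So the previous lemmas apply to $u^*$. In particular,
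$$
u^*=p_\alpha+O(|X|^{1+s}).
$$
Let $h^*:=-\partial_{x_d}u^*$. Since $u^*$ is even and convex in $x'$, we may take $-\varrho e_d$ as its minimum point on $\{x_d=-\varrho,\ y=0\}$.

\medskip
\noindent\textit{Step 2: Matching at $X_R$.}

The function $\varrho\mapsto h^*(-\varrho e_d)^2/u^*(-\varrho e_d)$ is continuous and positive on $[1,\infty)$. It tends to $0$ at infinity by Lemma \ref{LemValley}. Using the same lemma for $u$, we find for every large $R$ some $\varrho=\varrho(R)\ge1$ with
$$
\frac{h^*(-\varrho e_d)^2}{u^*(-\varrho e_d)}=\frac{h(X_R)^2}{u(X_R)},
$$
and $\varrho\to\infty$ as $R\to\infty$. Set
$$
\lambda:=\frac{h(X_R)}{h^*(-\varrho e_d)},\qquad\xi:=X_R+\lambda\varrho\,e_d,\qquad\tilde u(X):=\lambda^2u^*\Big(\frac{X-\xi}\lambda\Big).
$$
By these choices and \eqref{Grad},
\begin{equation}\label{Match}
\tilde u(X_R)=u(X_R),\qquad\nabla_x\tilde u(X_R)=\nabla_xu(X_R).
\end{equation}
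Moreover, Lemma \ref{LemValley} gives
$$
\frac{\lambda\varrho}R=\frac{u(X_R)}{R\,h(X_R)}\cdot\frac{\varrho\,h^*(-\varrho e_d)}{u^*(-\varrho e_d)}\to1.
$$
Consequently, $\lambda=o(R)$ and $\xi=o(R)$.

\medskip
\noindent\textit{Step 3: The two solutions coincide.}

Let $\eta:=X_R+Re_d=o(R)$, and define $w(X):=(u-\tilde u)(RX+\eta)$. This function is $L$-harmonic outside the union of
$$
\frac1RK-\frac\eta R\qquad\text{and}\qquad\frac\lambda RK^*+\frac{\xi-\eta}R.
$$
By \eqref{Position} for $K$ and $K^*$, both sets lie in $T_{\eps_0}$ when $R$ is large. By \eqref{Diff}, the functions $w_\pm$ are subsolutions, $w_+$ vanishes on $\ell-\eta/R$, and $w_-$ vanishes on $\ell+(\xi-\eta)/R$. We can therefore fix $R$ so large that $w$ is $\eps_0$-admissible.

Both $u$ and $\tilde u$ equal $p_\alpha+O(|X|^{1+s})$, so $w=O(|X|^{1+s})$. By \eqref{Match}, $w$ and $\nabla_xw$ vanish at $-e_d$. Proposition \ref{PropUniq}(2) gives $w\equiv0$. By \eqref{Scale}, this means that $u=u_f$ with $f=\lambda^2f^*((\cdot-\xi)/\lambda)$.
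\end{proof}

The classification follows:
\begin{proof}[Proof of Theorem \ref{Thm2}]
By Proposition \ref{PropGap}, $u$ has at most quadratic growth. We argue by induction on $d$, starting from $d=0$. In that case $u=c_1-c_2|y|^{2s}$ with $c_1,c_2\ge0$ and $c_1c_2=0$. So $u$ is constant, or $u=u_f$ for a negative constant $f$.

Let $d\ge1$. If $\partial_eu\equiv0$ for some $e\ne0$, then $u$ is a solution in one dimension less, and the induction hypothesis applies. Otherwise, we use Proposition \ref{PropCpt} if $\Lambda(u)$ is compact, and Proposition \ref{PropUnb} if it is not.

The polynomial $f$ is unique, because $\mu_u$ determines it on the non-empty open set $\{f<0\}$. If $u$ is a polynomial, then $\Lambda(u)$ is the zero set of a non-negative polynomial of degree at most two. So it is empty or an affine subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Existence follows from Lemmas \ref{LemModel} and \ref{LemBlow}. Let $v\not\equiv0$ be a global solution satisfying \eqref{Sub}, with $\Lambda(v)=\{f\le0\}$. This set has interior, so $v$ is not a polynomial. By Theorem \ref{Thm2}, $v=u_g$ for some $g\in\cQ$.

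Take $x_0$ in the interior of $\{f\le0\}=\{g\le0\}$. Both $f$ and $g$ are negative at $x_0$, so $g(x_0)=cf(x_0)$ for some $c>0$. On a line through $x_0$, a convex polynomial of degree at most two is determined by its negative value at $x_0$ and the set where it is non-positive. Hence $g=cf$. The solutions $v$ and $c^{1-s}u_f$ now have the same non-zero flux, and they coincide by Theorem \ref{Thm2}.
\end{proof}

\section{Solutions with critical growth}\label{SecCrit}
To prove Theorem \ref{Thm3}, we build a solution whose frequency increases from $2$ at the origin to $2+2s$ at infinity. The behavior at the origin is controlled by the following consequence of Theorem \ref{Thm2}.
\begin{lem}\label{LemSing}
Let $v\not\equiv0$ be a solution in a ball around the origin, with
\begin{equation}\label{Sym}
v(-x,y)=v(x,y),\qquad v(0)=\mu_v(0)=0.
\end{equation}
If $N(v;0^+)<2+2s$, then $N(v;0^+)=2$, and the blow-ups of $v$ are non-zero polynomials.
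\end{lem}
\begin{proof}
A blow-up $v_0$ inherits \eqref{Sym} by Proposition \ref{PropReg}, and it satisfies \eqref{Sub}. If $v_0=u_f$, then $\{f<0\}=\{\mu_{v_0}>0\}$ is non-empty, convex and symmetric. So it contains the origin, contrary to $\mu_{v_0}(0)=0$. Thus $v_0$ is a homogeneous polynomial of degree at most two. It vanishes at $0$ and is non-negative on $\R^d$, so its degree is two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
\textit{Step 1: Solutions in $B_1$.}

For $\eps\in[0,1)$ and $|c|\le\eps$, consider
$$
P_{\eps,c}:=-|y|^{2s}\Big(x_1^2-\eps x_2^2-\frac{1-\eps}{2+2s}\,y^2+c\Big).
$$
This function is $L$-harmonic in $\{y\ne0\}$ and vanishes on $\R^d$. Its flux is $2s(x_1^2-\eps x_2^2+c)$. Let $v_{\eps,c}$ be the unique minimizer of $\int_{B_1}|y|^a|\nabla v|^2$ among functions that equal $P_{\eps,c}$ on $\partial B_1$ and are non-negative on $\R^d\cap B_1$. It is a solution in $B_1$, and it is even in $x$. By the comparison principle, $v_{\eps,c}\ge P_{\eps,c}$, and $v_{\eps,c}$ depends continuously on $(\eps,c)$ in $L^\infty(B_1)$. By Proposition \ref{PropReg}, its flux at the origin is continuous in $(\eps,c)$ as well.

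Fix $\eps>0$. For $c=\eps$, the function $P_{\eps,c}$ is itself a solution in $B_1$. So $v_{\eps,\eps}$ vanishes at the origin and has positive flux there. For $c=-\eps$, we have $v_{\eps,c}(0)>0$, since otherwise $v_{\eps,c}\ge P_{\eps,c}$ would force a negative flux at the origin. Its flux at the origin is therefore zero. By the intermediate value theorem, there is $c$ for which $v_\eps:=v_{\eps,c}$ satisfies $v_\eps(0)=\mu_{v_\eps}(0)$. The product of these two numbers is zero, so $v_\eps$ satisfies \eqref{Sym}.

We have $v_\eps\ne P_{\eps,c}$. Indeed, the flux of $P_{\eps,c}$ is non-zero at the origin if $c\ne0$, and it changes sign if $c=0$. Hence $v_\eps$ has strictly less energy than $P_{\eps,c}$. The latter is a sum of homogeneous functions of degrees $2+2s$ and $2s$, which are $L$-harmonic in $\{y\ne0\}$ and vanish on $\R^d$. They are orthogonal on $\partial B_1$, and integration by parts gives
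$$
N(v_\eps;1)<N(P_{\eps,c};1)\le2+2s.
$$
By Lemma \ref{LemSing}, $N(v_\eps;0^+)=2$.

\medskip
\noindent\textit{Step 2: A global solution.}

As $\eps\to0$, we have $v_\eps\to P_{0,0}$. So $N(v_\eps;r)\to2+2s$ for each $r\in(0,1)$. Hence there are radii $r_\eps\to0$ with $N(v_\eps;r_\eps)=2+s$. The rescalings $v_\eps(r_\eps\,\cdot)/H(v_\eps;r_\eps)^{1/2}$ have frequency at most $2+2s$ on $(0,1/r_\eps)$, so they are locally bounded. A subsequence converges to a global solution $u$ that satisfies \eqref{Sym}, and
$$
N(u;1)=2+s,\qquad N(u;\cdot)\le2+2s.
$$
In particular, $u=O(|X|^{2+2s})$. By Lemma \ref{LemSing}, a blow-up $u_0$ of $u$ is a non-zero polynomial. Its trace vanishes on no open set. So $\Lambda(u)$ contains no open cone with vertex $0$, and the origin is a free boundary point.

\medskip
\noindent\textit{Step 3: The free boundary lies in no quadric.}

Suppose that a non-zero polynomial $Q$ of degree at most two vanishes on the free boundary. Then $Q(0)=0$. The free boundary is symmetric under $x\mapsto-x$, so the linear and the quadratic part of $Q$ both vanish on it. We may thus assume that $Q$ is homogeneous.

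Each component of $\{Q\ne0\}$ is an open cone that misses the free boundary. It is not contained in $\Lambda(u)$, so it is disjoint from $\Lambda(u)$. Thus $\Lambda(u)\subset\{Q=0\}$, and $\mu_u\equiv0$. By (L3), $u$ is a polynomial of degree less than four. Its trace is non-negative, so its degree is at most two. This contradicts $N(u;1)=2+s$.
\end{proof}

\appendix
\section{From subcritical to quadratic growth}
Franceschini-Savin \cite{FrS} showed that no homogeneous solution has degree in $(2,3)$ when $s=\frac12$. Carducci-Colombo \cite{CC} extended this to the interval $(2,2+2s)$ for all $s$. We repeat their argument in the form we need, and add a monotonicity formula for the endpoint.

\begin{proof}[Proof of Proposition \ref{PropGap}]
Let $u\not\equiv0$ satisfy \eqref{Sub}. By Proposition \ref{PropAlm}, $\nu:=N(u;\infty)\le2+2s$, and it suffices to show $\nu\le2$. Suppose that $\nu>2$. Let $u_\infty$ be a blow-down, and let $\bar u$ be its average over the orthogonal transformations of $\R^d$. The trace and the flux of $\bar u$ are non-negative.

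We claim that $\bar u\equiv0$. Granting this, the trace and the flux of $u_\infty$ vanish, since they are non-negative with zero averages. Then $u_\infty\equiv0$ by (L3), a contradiction.

In $\{y>0\}$, the function $\bar u$ is analytic, $L$-harmonic, $\nu$-homogeneous and radial in $x$. Its power series in $|x|^2/y^2$ is therefore determined by the first coefficient, and
$$
\bar u=c\,y^\nu\,{}_2F_1\Big(-\frac\nu2,\,s-\frac\nu2;\,\frac d2;\,-\frac{|x|^2}{y^2}\Big)\quad\text{ for some }c\in\R.
$$

\medskip
\noindent\textit{Case 1: $2<\nu<2+2s$.}

In this case, $\Gamma$ denotes Euler's Gamma function. The connection formula for ${}_2F_1$ at infinity \cite[15.8.2]{DLMF} gives, for $|x|=1$ and $y\to0^+$,
$$
\bar u=c\,\Gamma(\tfrac d2)\bigg[\frac{\Gamma(s)}{\Gamma(s-\frac\nu2)\Gamma(\frac{d+\nu}2)}+\frac{\Gamma(-s)}{\Gamma(-\frac\nu2)\Gamma(\frac{d+\nu}2-s)}\,y^{2s}\bigg]+O(y^2).
$$
Since $s-\frac\nu2\in(-1,0)$ and $-\frac\nu2\in(-2,-1)$, both fractions are negative. The sign of the trace gives $c\le0$, and the sign of the flux gives $c\ge0$. So $\bar u\equiv0$.

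\medskip
\noindent\textit{Case 2: $\nu=2+2s$.}

Now the series terminates, and $\bar u$ is a multiple of
$$
P:=|y|^{2s}\Big(\frac d{2+2s}\,y^2-|x|^2\Big).
$$
This function has zero trace and flux $2s|x|^2$. So $\bar u=c'P$ with $c'\ge0$. Green's formula in $B_R\cap\{y>0\}$ gives
$$
\int_{\partial B_R\cap\{y>0\}}y^a\,(P\,\partial_ru-u\,\partial_rP)=2s\int_{\{|x|<R\}}|x|^2u(x,0)\,dx\ge0.
$$
Since $P$ is $\nu$-homogeneous, this says that
$$
E(R):=R^{-\nu}\int_{\partial B_1}|y|^a\,u(RX)P(X)
$$
is non-decreasing. By \eqref{Sub}, it tends to $0$ along a sequence $R\to\infty$. Hence $E\le0$. Passing to the blow-down, we obtain
$$
c'\int_{\partial B_1}|y|^aP^2=\int_{\partial B_1}|y|^au_\infty P\le0.
$$
So $c'=0$, which proves the claim.
\end{proof}

\end{document}
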